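\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{dfs}{Definition}[subsection]
\newtheorem{lms}[dfs]{Lemma}
\newtheorem{thms}[dfs]{Theorem}
\newtheorem{props}[dfs]{Proposition}
\newtheorem{qus}[dfs]{Question}
\newtheorem{cors}[dfs]{Corollary}
\newtheorem{rems}[dfs]{Remark}

\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\her}{\operatorname{her}}
\newcommand{\cl}[1]{\langle #1\rangle}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Stability and the radius of comparison]
{Stability and the radius of comparison without finiteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be an exact C$^*$-algebra with a full element. We prove that the radius of comparison of $A$ relative to its largest Cuntz class vanishes if and only if every $\sigma$-unital full hereditary subalgebra of $A\otimes\K$ without unital quotients or bounded 2-quasitraces is stable. Blackadar, Robert, Tikuisis, Toms and Winter obtained this when all projections in all quotients are finite. For arbitrary $A$ we find the precise condition by which the two properties differ. We also answer a question of the same authors by showing that $W(A)$ is hereditary in $Cu(A)$ for every C$^*$-algebra: a class dominated by one from $\M_n(A)$ has a representative in $\M_{2n}(A)$, and $2n$ is optimal. Two examples mark the limits of the stability theorem. One of them is a nuclear counterexample to the Global Glimm Problem.
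\end{abstract}

\maketitle

\section{Introduction}

A stable C$^*$-algebra has no nonzero unital quotient and no nonzero bounded 2-quasitrace. Following Ortega, Perera and R\o rdam \cite{OPR}, we call the conjunction of these two conditions property (S). Whether it forces stability depends on comparison in the Cuntz semigroup. Blackadar, Robert, Tikuisis, Toms and Winter made this precise using $r_{A,\infty}$, the radius of comparison of $A$ relative to the largest element of $Cu(A)$. By \cite[Theorem 4.2.1]{BRTTW}, if $r_{A,\infty}=0$ then property (S) implies stability for the $\sigma$-unital full hereditary subalgebras of $A\otimes\K$. They proved the converse under the assumption that no quotient of $A\otimes\K$ has an infinite projection. Bosa and Petzka \cite{BP} later dealt with simple algebras, by showing that $\omega$-comparison and $\beta$-comparison agree for them.

Our main result, Theorem \ref{main}, is that \emph{the converse holds for every exact C$^*$-algebra with a full element}, with no condition on projections or ideals. For a general algebra we show that $r_{A,\infty}=0$ is equivalent to the stability statement together with a splitting property for full elements in the properly infinite quotients. This property is vacuous under the finiteness assumption of \cite{BRTTW} and is obvious for simple algebras, so both earlier cases are recovered. As an application, an exact C$^*$-algebra is purely infinite precisely when it is traceless and has $\omega$-comparison.

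The principal step is to prove that exactness implies the splitting property. In particular, a unital exact C$^*$-algebra without tracial states contains two orthogonal full positive elements. The closest earlier work is the preprint \cite{OAI}, which shows that exact weakly purely infinite algebras are purely infinite. We borrow two ideas from it, identified in Section \ref{splitting}, but use none of its theorems. Its hypothesis is that a fixed multiple of \emph{every} positive element is properly infinite. Here only one full projection is assumed properly infinite, and ideals may carry traces.

One might hope to obtain the splitting property, with no appeal to exactness, from the mere absence of finite-dimensional representations. This is false. We construct a unital nuclear C$^*$-algebra whose primitive quotients are all isomorphic to the CAR algebra and which has no two orthogonal full positive elements. It gives a negative answer to the Global Glimm Problem (see \cite{TV} and \cite[Problem LXXIII]{STW}). A second example shows that the Corona Factorization Property cannot be added to the equivalent conditions of Theorem \ref{main}, even for algebras of type I.

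The finiteness assumption appears once more in \cite{BRTTW}. Together with finite radius of comparison, it is used in Theorem 4.4.1 of that paper to prove that the classical Cuntz semigroup $W(A)$ is hereditary in $Cu(A)$. The same conclusion is known for algebras of stable rank one \cite{ABP} and for certain continuous fields \cite{ABPP}. Question 4.4.3 of \cite{BRTTW} asks whether it can fail, and its authors expected that it can. We show in Theorem \ref{hereditary} that \emph{it holds for every C$^*$-algebra}, and we determine the optimal matrix size.

Section \ref{prelim} collects background. Section \ref{splitting} treats the splitting property and the Global Glimm Problem. Section \ref{applications} contains the results on stability and on $W(A)$.

\section{Preliminaries}\label{prelim}

\subsection{Basic notation}
Ideals are closed and two-sided, and an element is full if it lies in no proper ideal. For a positive element $a$ of a C$^*$-algebra $D$ we put $\her(a)=\overline{aDa}$. If $D$ has a full projection and $a$ is full, then $(a-\epsilon)_+$ is full for small $\epsilon>0$. If $D$ is unital and $a$ is full, then $\sum_i r_i^*ar_i=1$ for finitely many $r_i\in D$. Functions which do not vanish at $0$ are applied in the unitization. We use freely that exactness passes to subalgebras, to stabilizations and, by a theorem of Kirchberg, to quotients \cite[Section 9.4]{BO}.

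\subsection{The Cuntz semigroup}
We write $\precsim$ for Cuntz subequivalence and $\cl a\in Cu(A)$ for the class of $a\in(A\otimes\K)_+$. The classes with a representative in some $\M_n(A)$ form $W(A)$. For suprema and the compact containment relation $\ll$ we refer to \cite{CEI}. Recall that $\cl{(a-\epsilon)_+}\ll\cl a=\sup_{\epsilon>0}\cl{(a-\epsilon)_+}$. Two further facts will be needed.
\begin{enumerate}
\item[{\bf F1}] If $b\precsim a$ and $\epsilon>0$, then $(b-\epsilon)_+=r^*ar$ for some $r$ \cite[Proposition 2.4]{Ror92}.
\item[{\bf F2}] A quotient map $\pi$ of $A\otimes\K$ induces a surjection of Cuntz semigroups which preserves suprema of increasing sequences. If $\pi(b)\precsim\pi(a)$, then $\cl b\leq\cl a+\cl k$ for some positive $k\in\ker\pi$ \cite{CRS}.
\end{enumerate}
We write $x\leq_s y$ when $(k+1)x\leq ky$ for some $k\in\N$. If $A$ has a full element, then $Cu(A)$ has a largest element $\infty$, and a class $y$ is called full when $\sup_n ny=\infty$.

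\subsection{Functionals and the radius of comparison}
A functional on $Cu(A)$ is an additive, order preserving map to $[0,\infty]$ which preserves $0$ and suprema of increasing sequences. For a full positive $a$, the radius of comparison $r_{A,a}$ is the infimum of those $r>0$ for which
\[
\lambda(x)+r\lambda(\cl a)\leq\lambda(y)\ \text{ for all functionals }\lambda
\quad\Longrightarrow\quad x\leq y.
\]
It is written $r_{A,\infty}$ when $\cl a=\infty$. Let us call $y\in Cu(A)$ \emph{unbounded} if $\lambda(y)=\infty$ for every nonzero functional $\lambda$. The class $\infty$ is unbounded. Hence $r_{A,\infty}=0$ if and only if $\infty$ is the only unbounded class. The next lemma is standard.

\begin{lms}\label{unbounded}
Suppose that $A$ has a full element and that $y\in Cu(A)$ is unbounded.
\begin{enumerate}
\item[(i)] The class $y$ is full.
\item[(ii)] If $y=\cl b$ and $x\ll\infty$, then $x\leq_s\cl{(b-\epsilon)_+}$ for some $\epsilon>0$.
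\item[(iii)] If $y\leq z+u$ with $z$ full and $u\ll\infty$, then $z$ is unbounded.
\end{enumerate}
\end{lms}

\begin{proof}
(i). The map which is $0$ on the classes below $\sup_n ny$ and $\infty$ on all others is a functional. It vanishes at $y$, so it is zero.

(ii). Choose $x_1$ with $x\ll x_1\ll\infty$. By (i), $x_1$ is below a multiple of $y$. By \cite[Proposition 2.1]{OPR}, we have $x_1\leq_s y$ provided that $f(x_1)<1$ for every additive, order preserving $f\colon Cu(A)\to[0,\infty]$ with $f(y)=1$. For such an $f$, the formula $\tilde f(z)=\sup_{z'\ll z}f(z')$ defines a functional \cite[Lemma 2.4.1]{BRTTW}. It is finite at $y$, hence zero, and so $f(x_1)\leq\tilde f(\infty)=0$. Thus $(k+1)x\ll(k+1)x_1\leq ky$ for some $k$, which gives (ii).

(iii). We have $u\leq nz$ for some $n$, and so $y\leq(n+1)z$.
\end{proof}

\section{Splitting full elements}\label{splitting}

\subsection{The splitting property}

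\begin{dfs}
A C$^*$-algebra $A$ has the \emph{splitting property} if the following holds in every quotient of $A\otimes\K$ which contains a full properly infinite projection: for each full positive element $d$, there are two orthogonal full positive elements in $\her(d)$.
\end{dfs}

By iteration, $\her(d)$ then contains an infinite sequence of pairwise orthogonal full positive elements. There is nothing to check if projections in quotients of $A\otimes\K$ are finite. Simple algebras have the property, because a simple algebra with an infinite projection has no one-dimensional hereditary subalgebra.

\subsection{Exact algebras}

\begin{thms}\label{exactsplit}
Every exact C$^*$-algebra has the splitting property.
\end{thms}

The proof rests on two lemmas. In the second, a projection is put in general position by making it a graph with adjustable entries. The first uses a nonexact tuple to supply the entries. Both devices are adapted from \cite{OAI}, where they are applied in weakly purely infinite algebras.

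\begin{lms}\label{avoid}
Let $E$ be unital, properly infinite and exact. For every $x\in E$ there is a contraction $h\in E$ such that $x-h$ is full.
\end{lms}

\begin{proof}
Take isometries $s_1,s_2,\dots\in E$ with orthogonal ranges, and put $x_l=s_l^*xs_l$ for $l=1,2$. We claim that there are $N\in\N$ and unitaries $X_1,X_2\in\M_N(\mathbb C)$ such that no $*$-homomorphism $C^*(x_1,x_2)\to\M_N(\mathbb C)$ sends $x_l$ to $X_l$ for both $l$. Indeed, $C^*(F_2)$ is residually finite-dimensional by Choi's theorem \cite[Section 7.4]{BO}. If the claim failed, a direct product of such homomorphisms would map the exact algebra $C^*(x_1,x_2)$ onto $C^*(F_2)$. But $C^*(F_2)$ is not exact, by Wassermann's theorem \cite[Section 3.7]{BO}.

Define $\iota\colon\M_N(\mathbb C)\to E$ by $\iota(e_{ij})=s_is_j^*$. This map remains injective in every nonzero quotient of $E$. Put $h=s_1\iota(X_1)s_1^*+s_2\iota(X_2)s_2^*$. If $x=h$ in a nonzero quotient, then $x_l=\iota(X_l)$ there for $l=1,2$, contrary to the choice of the $X_l$.
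\end{proof}

We regard elements of $E^n$ as columns.

\begin{lms}\label{graph}
Let $E$ be unital, properly infinite and exact. Let $W,\xi\in E^n$ be such that $W^*W=1$ and $\xi^*\xi$ is full. Then there is an isometry $u\in E$ such that $\xi^*(1-VV^*)\xi$ is full, where $V=Wu$.
\end{lms}

\begin{proof}
Choose $r_1,\dots,r_m\in E$ with $\sum_i r_i^*\xi^*\xi r_i=1$, and isometries $s_0,\dots,s_m\in E$ with orthogonal ranges. Put $a_i=s_i^*W^*\xi$ for $0\leq i\leq m$. With $i$ now running from $1$ to $m$, set
\[
R=\sum_i r_i^*a_0^*a_0r_i,\qquad
\rho_i=r_i\max\bigl(R,\tfrac1{m+1}\bigr)^{-1/2},\qquad
U_i=a_0\rho_i,\qquad x=\sum_i a_i\rho_i.
\]
Note that $\sum_iU_i^*U_i\leq1$, with equality in any quotient in which $R\geq\frac1{m+1}$. By Lemma \ref{avoid} there is a contraction $h$ such that $x-h$ is full. Let
\[
g=s_0+\sum_i s_ihU_i^*.
\]
Then $1\leq g^*g\leq m+1$, and we take $u=g(g^*g)^{-1/2}$.

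Pass to the quotient by the ideal generated by $\xi^*(1-VV^*)\xi$. There $\xi=VV^*\xi$, so $\xi=Wgc$ for some $c$. Multiplying by $s_0^*W^*$ and $s_i^*W^*$, we find $c=a_0$ and $a_i=hU_i^*a_0$. Moreover $\xi^*\xi=a_0^*g^*ga_0\leq(m+1)a_0^*a_0$, whence $R\geq\frac1{m+1}$. Therefore
\[
x=\sum_i hU_i^*a_0\rho_i=h\sum_iU_i^*U_i=h.
\]
Since $x-h$ is full, the quotient is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exactsplit}]
Let $D$ be an exact C$^*$-algebra with a full properly infinite projection $p$, and let $d\in D_+$ be full. Put $E=pDp$. We have $d\precsim p$, so by {\bf F1} a full cut-down $(d-\epsilon)_+$ is Murray--von Neumann equivalent to an element of $E$. Such an equivalence induces an isomorphism of hereditary subalgebras which preserves Cuntz classes. We may therefore assume that $d$ is a contraction in $E$.

Choose $n$ such that $1$ is a sum of $n$ elements of the form $r^*dr$ with $r\in E$. We prove the following statement for $j=0,\dots,n$.
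\begin{enumerate}
\item[$(*_j)$] There are a full positive contraction $a\in\her(d)$ and $w_1,\dots,w_n\in\overline{dE}$ such that $\sum_iw_i^*w_i=1$ and $aw_i=0$ for $i\leq j$.
\end{enumerate}
For $j=0$ take $a=d$. From $(*_n)$ we get the orthogonal full elements $a$ and $\sum_iw_iw_i^*$ of $\her(d)$, which proves the theorem.

Assume $(*_j)$ with $j<n$. Apply Lemma \ref{graph} to $W=(w_i)_i$ and to the column $\xi$ whose only nonzero entry is $a$, in position $j+1$. We obtain $V=Wu$ such that
\[
k=a(1-vv^*)a
\]
is full, where $v=w_{j+1}u$. Choose $\eta\in(0,1)$ with $(k-\eta)_+$ full, and put $c=a(k-\eta)_+a$. In a quotient where $c=0$ we have $a(k-\eta)_+=0$, hence $k(k-\eta)_+=0$, hence $(k-\eta)_+=0$. So $c$ is full. For $y\in E$ and $\zeta=a(k-\eta)_+^{1/2}y$ we have
\[
\zeta^*(1-vv^*)\zeta=y^*k(k-\eta)_+y\geq\eta\,y^*(k-\eta)_+y\geq\eta\,\zeta^*\zeta.
\]
These elements $\zeta$ are dense in $\overline{cE}$, so $\zeta^*vv^*\zeta\leq(1-\eta)\zeta^*\zeta$ for all $\zeta\in\overline{cE}$.

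Let $a'=(c-\gamma)_+$ with $\gamma>0$ so small that $a'$ is full, and let $e\in C^*(c)$ be a positive contraction with $ea'=a'$. Taking $\zeta=e$ gives $\|ev\|<1$. Let $W'$ be obtained from $V$ by replacing the entry $v$ with $(1-e)v$. Then $\|W'-V\|<1$, so $W'^*W'$ is invertible. The entries of $W'$ lie in $\overline{dE}$. The first $j$ of them are annihilated by $a'$ because $a'\in\her(a)$, and the next one because $a'(1-e)=0$. Thus $a'$ and the entries of $W'(W'^*W')^{-1/2}$ satisfy $(*_{j+1})$.
\end{proof}

\begin{cors}\label{traceless}
A unital exact C$^*$-algebra without tracial states contains an infinite sequence of pairwise orthogonal full positive elements.
\end{cors}

\begin{proof}
A functional taking the value $1$ at $\cl1$ comes from a normalized 2-quasitrace \cite{ERS}, which is a trace by Haagerup's theorem \cite{Haa}. So $\cl1$ is unbounded, and $(k+1)\cl1\leq k\cl1$ for some $k$ by Lemma \ref{unbounded}(ii). Then $2k\cl1\leq k\cl1$, so $1_k$ is properly infinite and Theorem \ref{exactsplit} applies.
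\end{proof}

\subsection{The Global Glimm Problem}
A C$^*$-algebra is nowhere scattered if no quotient of it has a nonzero elementary ideal. It has the Global Glimm Property if for every positive $a$ and $\epsilon>0$ there is $r\in\her(a)$ with $r^2=0$ such that the ideal generated by $r$ contains $(a-\epsilon)_+$. The Global Glimm Problem asks whether the first property implies the second \cite{TV}, \cite[Problem LXXIII]{STW}. The next theorem answers it. It also shows that in Corollary \ref{traceless} the absence of traces cannot be weakened to the absence of finite-dimensional representations.

\begin{thms}\label{glimm}
There is a separable, unital, nuclear C$^*$-algebra $A$ such that every primitive quotient of $A$ is the CAR algebra, and $A$ does not contain two orthogonal full positive elements. In particular, $A$ is nowhere scattered and fails the Global Glimm Property.
\end{thms}

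Badly behaved fields of CAR algebras over infinite products occur already in \cite{HRW}. The obstruction used here is the Borsuk--Ulam theorem for products of spheres that is familiar from hyperplane mass partitions (see \cite{MVZ}). We include its short proof.

\begin{proof}
For $k\geq1$ let $G_k=(\Z/2)^{2k}$ act freely on
\[
Z_k=\prod_{j=1}^{2k}S^{2^{j-1}},
\]
the $j$th generator acting by the antipodal map of the $j$th sphere. Let $G_k$ act also on $\M_{2^k}=\M_2(\mathbb C)^{\otimes k}$, with generators $2i-1$ and $2i$ conjugating the $i$th tensor factor by
$\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ respectively. Let $A_k$ be the algebra of continuous equivariant maps $Z_k\to\M_{2^k}$. It is the section algebra of a locally trivial $\M_{2^k}$-bundle over $X_k=Z_k/G_k=\prod_{j\leq2k}\mathbb{RP}^{2^{j-1}}$. Embed $A_k$ in $A_{k+1}$ by composing with the projection $Z_{k+1}\to Z_k$ and tensoring with $1_2$. The inductive limit $A$ is separable, unital and nuclear.

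The centre $\mathrm C(X_k)$ of $A_k$ is central in $A$. An irreducible representation $\pi$ of $A$ sends it to the scalars, so $\pi(A_k)\cong\M_{2^k}$ for every $k$. Hence $\pi(A)$ is the CAR algebra. It contains no nonzero compact operator, and so $A$ is nowhere scattered.

We view $A$ as an algebra of continuous functions from $Z=\prod_{j\geq1}S^{2^{j-1}}$ to the CAR algebra. We claim that every self-adjoint $f\in A$ takes a scalar value at some point. By approximation and compactness of $Z$, it is enough to treat $f\in A_k$.

The tensor products of Pauli matrices and identity matrices form a real basis of the self-adjoint part of $\M_{2^k}$. They are eigenvectors for $G_k$, and each character of $G_k$ occurs exactly once. Thus the trace-free part of $f$ is a section of $\bigoplus_{\chi\neq1}L_\chi$, where $L_\chi$ is the real line bundle over $X_k$ associated with the character $\chi$. We have
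\[
H^*(X_k;\Z/2)=(\Z/2)[x_1,\dots,x_{2k}]\big/\bigl(x_j^{2^{j-1}+1}:j\leq2k\bigr).
\]
Let $P_l$ be the product in this ring of all nonzero linear forms in $x_1,\dots,x_l$. The top Stiefel--Whitney class of our bundle is $P_{2k}$. We show by induction that
\[
P_l=x_1x_2^2\cdots x_l^{2^{l-1}}.
\]
This is clear for $l=1$. In general $P_l=P_{l-1}\prod_v(x_l+v)$, where $v$ runs over the $2^{l-1}$ linear forms in $x_1,\dots,x_{l-1}$. By the inductive hypothesis $P_{l-1}v=0$ for every such $v$, so $P_l=P_{l-1}x_l^{2^{l-1}}$. It follows that $P_{2k}\neq0$. Every section of the bundle therefore has a zero, which proves the claim.

If $a,b\in A_+$ were orthogonal and full, then $a(z)-b(z)$ would have both positive and negative spectrum for every $z\in Z$, contradicting the claim. Finally, the Global Glimm Property would give a full $r\in A$ with $r^2=0$, and then $r^*r$ and $rr^*$ would be such a pair.
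\end{proof}

\section{Applications to stability and to $W(A)$}\label{applications}

\subsection{Property (S) and the vanishing of $r_{A,\infty}$}
Let $A$ be a C$^*$-algebra with a full element. The conditions compared in \cite[Theorem 4.2.1]{BRTTW} are the following.
\begin{enumerate}
\item[{\bf S1}] We have $\sum_{i=1}^\infty y_i=\infty$ in $Cu(A)$ whenever there is an increasing sequence $(x_i)$ with full supremum such that $x_i\leq_sy_i$ for all $i$.
\item[{\bf S2}] Every $\sigma$-unital full hereditary subalgebra of $A\otimes\K$ with property (S) is stable.
\item[{\bf S3}] $r_{A,\infty}=0$.
\end{enumerate}
That theorem states that {\bf S3} $\Rightarrow$ {\bf S1} $\Leftrightarrow$ {\bf S2} always, and that {\bf S2} $\Rightarrow$ {\bf S3} if the projections in all quotients of $A\otimes\K$ are finite. We use its first assertion and improve the second.

\begin{thms}\label{main}
Let $A$ be a C$^*$-algebra with a full element. Then {\bf S3} holds if and only if {\bf S2} holds and $A$ has the splitting property. In particular, {\bf S1}, {\bf S2} and {\bf S3} are equivalent whenever $A$ is exact.
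\end{thms}

\begin{rems}{\rm
The implication {\bf S1} $\Rightarrow$ {\bf S3} is not a formal property of ordered semigroups (compare \cite{BP}). The semigroup $\{0,1,\infty\}$ with $1+1=\infty$ satisfies {\bf S1}, and even $\omega$-comparison, although its element $1$ is unbounded.}
\end{rems}

The difficulty is that the hereditary subalgebra of an unbounded class may have unital quotients. We deal with them in three lemmas. The first is a relative, for full elements only, of the diagonalization theorem for purely infinite algebras in \cite{OAI}.

\begin{lms}\label{dense}
Let $Q$ be a unital C$^*$-algebra in which $1\oplus1\precsim d$ for every full $d\in Q_+$. For every $x\in Q$ and $\eta>0$ there is a self-adjoint $h\in Q$ with $\|h\|\leq\eta$ such that $x-h$ is full.
\end{lms}

\begin{proof}
By {\bf F1}, $d^{1/2}Q$ contains two isometries with orthogonal ranges whenever $d\in Q_+$ is full. Let $s_1,s_2$ be such a pair for $d=1$. Put $z=s_1^*xs_2$ and fix $0<\theta<\eta^2$. Let $J$ be the ideal generated by $(\theta-z^*z)_+$. In $Q/J$ we can write $z=v|z|$ with $v$ an isometry and $|z|$ invertible.

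The projection $vs_1s_1^*v^*$ is full in $Q/J$. Adding $(\theta-z^*z)_+$ to a positive lift of it, we obtain a full positive lift $f_0\in Q$. Choose $\gamma\in(0,1)$ with $(f_0-\gamma)_+$ full, and put $f=\min(1,f_0/\gamma)$. This contraction lifts the same projection and acts as a unit on $(f_0-\gamma)_+$. Hence there is an isometry $s$ with $fs=s$.

The element $(\theta-z^*fz)_+$ is full too. Indeed, in a nonzero quotient where it vanishes we have $z^*z\geq z^*fz\geq\theta$, so this is a quotient of $Q/J$. But then $z^*fz=|z|s_1s_1^*|z|$ is not invertible, a contradiction. So there is an isometry $t\in(\theta-z^*fz)_+^{1/2}Q$. It satisfies $t^*z^*fzt\leq\theta$, and therefore
\[
\|s^*zt\|=\|s^*f^{1/2}zt\|\leq\theta^{1/2}<\eta.
\]
Put $h=\eta(s_1st^*s_2^*+s_2ts^*s_1^*)$. Then $\|h\|\leq\eta$, and $(s_1s)^*(x-h)(s_2t)=s^*zt-\eta$ is invertible.
\end{proof}

In the next two lemmas we assume that $A$ has a full element, satisfies {\bf S1} and has the splitting property. We write $D=A\otimes\K$, and we fix an increasing sequence $x_i\ll\infty$ with supremum $\infty$. By Lemma \ref{unbounded}(ii), $x_i\leq_sy$ for every unbounded $y$. So {\bf S1} gives
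\begin{equation}\label{sums}
\sum_{i=1}^\infty y_i=\infty\quad\text{whenever all the $y_i$ are unbounded.}
\end{equation}

\begin{lms}\label{quotient}
Let $\cl b$ be unbounded, let $t\in\her(b)$ be self-adjoint and let $\theta>0$. Put $c=(\theta-t)_+b(\theta-t)_+$. Let $I$ be the ideal of $D$ generated by $c$, let $\pi\colon D\to D/I$ be the quotient map, and put $Q=\pi(\her(b))$.
\begin{enumerate}
\item[(i)] If $d\in D_+$ and $\pi(d)$ is full, then $\cl c+\cl d$ is unbounded.
\item[(ii)] If $I\neq D$, then $Q$ is unital, $\pi(t)\geq\theta1_Q$, and $1_Q\oplus1_Q\precsim d$ for every full $d\in Q_+$.
\end{enumerate}
\end{lms}

\begin{proof}
(i). The element $(\theta-t)_+^2+(t-\theta/2)_+$ is positive and invertible in the unitization. Multiplying it on both sides by $b^{1/2}$, we see that $\cl b\leq\cl c+\cl{(t-\theta/2)_+}$. The last class is compactly contained in $\infty$, and $\cl c+\cl d$ is full. Now apply Lemma \ref{unbounded}(iii).

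(ii). Since $b$ is full, $Q$ is a nonzero full hereditary subalgebra of $D/I$. The element $(\theta-\pi(t))_+$ annihilates $\pi(b)$, and hence all of $Q$. Therefore $p=1-\theta^{-1}(\theta-\pi(t))_+$, which belongs to $Q$, is a unit for $Q$, and $\pi(t)\geq\theta p$.

Nonzero functionals on $Cu(D/I)$ pull back to nonzero functionals on $Cu(A)$, so $\cl p=\cl{\pi(b)}$ is unbounded. As $\cl p\ll\infty$, Lemma \ref{unbounded}(ii) gives $(k+1)\cl p\leq k\cl p$ for some $k$. Thus $D/I$ contains a full properly infinite projection, of class $k\cl p$.

Let $d\in Q_+$ be full. The splitting property provides pairwise orthogonal full positive elements $d_1,d_2,\dots\in\her(d)$. Lift each $d_i$ to some $\tilde d_i\in D_+$. By (i) and \eqref{sums}, $\sum_i(\cl c+\cl{\tilde d_i})=\infty$. Applying $\pi$, we get $\cl d\geq\sum_i\cl{d_i}=\infty\geq2\cl p$.
\end{proof}

\begin{lms}\label{cut}
If $y\in Cu(A)$ is unbounded and $x\ll\infty$, then there are $y_1,y'\in Cu(A)$ such that $y_1+y'\leq y$, $x\leq_sy_1$, and $y'$ is unbounded.
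\end{lms}

\begin{proof}
Write $y=\cl b$. By Lemma \ref{unbounded}(ii) there is $\delta>0$ with $2x\leq_s\cl{(b-3\delta)_+}$.

We first perturb $b$. Apply Lemma \ref{quotient} to the pair $(b,\delta)$ in place of $(t,\theta)$, and call the resulting objects $c_0,I_0,\pi_0,Q_0$. If $I_0\neq D$, then by Lemma \ref{dense} and lifting there is a self-adjoint $h\in\her(b)$ with $\|h\|\leq\delta$ such that $\pi_0(b-h)-2\delta1_{Q_0}$ is full in $Q_0$. If $I_0=D$, let $h=0$. Put
\[
t=b-h,\qquad e=(t-2\delta)_+.
\]
We have $b-3\delta\leq t-2\delta\leq e$. Multiplying on both sides by $(b-3\delta)_+^{1/2}$ shows that $(b-3\delta)_+\precsim e$. Hence $2x\leq_s\cl e$.

Now apply Lemma \ref{quotient} to $(t,2\delta)$, obtaining $c,I,\pi,Q$. Note that $c$ and $e$ are orthogonal elements of $\her(b)$. If $I=D$, then $\cl c$ is unbounded by Lemma \ref{quotient}(i), and we take $y_1=\cl e$ and $y'=\cl c$.

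Suppose that $I\neq D$. Then $\pi(t)\geq2\delta1_Q$, so $\pi(b)\geq\delta1_Q$ and $\pi(c_0)=0$. Thus $Q$ is a quotient of $Q_0$, and by the choice of $h$ the element $\pi(e)=\pi(t)-2\delta1_Q$ is full in $Q$. By Lemma \ref{quotient}(ii) there are isometries $u_1,u_2\in\overline{\pi(e)Q}$ with orthogonal ranges. Lift $u_1u_2^*$ to $r_0\in\her(e)$, and lift $u_1u_1^*-u_2u_2^*$ to a self-adjoint $g\in\her(e)$. Then $r=g_+r_0g_-$ lifts $u_1u_2^*$ and satisfies $r^2=0$. Define
\[
d=(r^*r-\tfrac12)_+,\qquad f=\min(1,2r^*r),\qquad e_1=(1-f)e(1-f).
\]
The elements $d$ and $e_1$ are orthogonal and lie in $\her(e)$. So $y_1=\cl{e_1}$ and $y'=\cl c+\cl d$ satisfy $y_1+y'\leq y$. Since $\pi(d)=\frac12u_2u_2^*$ is full, $y'$ is unbounded by Lemma \ref{quotient}(i).

It remains to compare $x$ with $y_1$. From $1\leq2(1-f)^2+2f^2$ we get $\cl e\leq\cl{e_1}+\cl f$. Also $fr=0$, so $r=(1-f)r\in\overline{(1-f)e^{1/2}D}=\overline{e_1D}$. Hence $\cl f=\cl{rr^*}\leq\cl{e_1}$, and $\cl e\leq2y_1$. For some $k$ we therefore have $(2k+2)x\leq k\cl e\leq2ky_1$, which gives $x\leq_sy_1$.
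\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $A$ satisfies {\bf S2}, and hence {\bf S1}, and has the splitting property. Let $y$ be unbounded. Apply Lemma \ref{cut} to $y$ and $x_1$, then to the resulting unbounded class and $x_2$, and so on. This produces classes $y_i$ with $x_i\leq_sy_i$ and $y_1+\dots+y_n\leq y$ for all $n$. By {\bf S1}, $y\geq\sum_iy_i=\infty$. So {\bf S3} holds.

Conversely, assume {\bf S3}. We know that {\bf S2} follows. Let $\pi$ be a quotient map of $A\otimes\K$ whose range contains a full properly infinite projection $p$, so that $\cl p=\infty$. Let $d$ be positive with $\pi(d)$ full. Then $\cl p\leq n\cl{\pi(d)}$ for some $n$, and by {\bf F2} we have $\infty\leq n\cl d+\cl k$ for some positive $k\in\ker\pi$. Thus $\cl d+\cl k$ is unbounded, and so equals $\infty$. Hence $\cl{\pi(d)}\geq2\cl p$, and $\her(\pi(d))$ contains two orthogonal projections equivalent to $p$. This is the splitting property.

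The last assertion now follows from Theorem \ref{exactsplit}.
\end{proof}

Recall that $Cu(A)$ has $\omega$-comparison if $x\leq\sum_{i=1}^\infty y_i$ whenever $x\leq_sy_i$ for all $i$. We call $A$ traceless if all functionals on $Cu(A)$ take values in $\{0,\infty\}$.

\begin{cors}
For an exact C$^*$-algebra $A$ the following are equivalent.
\begin{enumerate}
\item[(i)] $Cu(A)$ has $\omega$-comparison.
\item[(ii)] $r_{I,\infty}=0$ for every ideal $I$ of $A$ which has a full element.
\item[(iii)] If $x\in Cu(A)$ and $\lambda(x)\in\{0,\infty\}$ for all functionals $\lambda$, then $2x=x$.
\end{enumerate}
In particular, $A$ is purely infinite if and only if it is traceless and $Cu(A)$ has $\omega$-comparison.
\end{cors}

\begin{proof}
The proof of \cite[Corollary 4.2.5]{BRTTW} shows that (i) holds exactly when every ideal with a full element satisfies {\bf S1}. So (i) and (ii) are equivalent by Theorem \ref{main}. Functionals on $Cu(I)$ extend to $Cu(A)$ by giving them the value $\infty$ outside $Cu(I)$. The hypothesis on $x$ in (iii) therefore says that $x$ is unbounded in the ideal it generates. The conclusion says that $x$ is the largest class of that ideal. Hence (ii) and (iii) are equivalent. Finally, $A$ is purely infinite if and only if $2x=x$ for all $x\in Cu(A)$ \cite[Section 4]{KR}.
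\end{proof}

\subsection{More on stability: the Corona Factorization Property}
Condition {\bf S2} implies the Corona Factorization Property \cite[Remark 4.2.4]{BRTTW}. We show that the converse fails. The Euler class obstruction to stability below is the one used by R\o rdam in \cite{Ror97}. The algebra is not simple, and we make no claim about the simple case, which is discussed in \cite{BP}.

\begin{props}\label{cfp}
There is a separable C$^*$-algebra $B$ of type I which has property (S) and the Corona Factorization Property, but is not stable.
\end{props}

\begin{proof}
Let $w$ run over the finite words in the alphabet $\N$, including the empty word, and write $|w|$ for the length. For $j\geq1$ put $X_j=\prod_w\mathbb{CP}^{(j+|w|)!}$. Then $X_j=\mathbb{CP}^{j!}\times X_{j+1}^{\N}$, with coordinate maps $\pi_i\colon X_j\to X_{j+1}$. Let $L_w$ be the Hilbert $\mathrm C(X_j)$-module of sections of the tautological line bundle of the $w$th factor, and set
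\[
H_j=\bigoplus_wL_w^{\oplus j(j+1)\cdots(j+|w|-1)}
=L_\emptyset\oplus\bigoplus_{i\in\N}(\pi_i^*H_{j+1})^{\oplus j}.
\]
Define $\phi_j\colon\mathcal L(H_{j+1})\to\mathcal L(H_j)$ by $\phi_j(T)=0\oplus\bigoplus_i(\pi_i^*T)^{\oplus j}$. It is injective and strictly continuous on bounded sets, and its range meets $\K(H_j)$ only in $0$. Let $\Phi_j=\phi_1\circ\dots\circ\phi_{j-1}$, with $\Phi_1$ the identity. Let $B_j\subseteq\mathcal L(H_j)$ be the closed span of
\[
\K(H_j),\quad\phi_j(\K(H_{j+1})),\quad\phi_j\phi_{j+1}(\K(H_{j+2})),\ \dots
\]
Then $B_j=\K(H_j)+\phi_j(B_{j+1})$ is a split extension of $B_{j+1}$ by $\K(H_j)$. Put $B=B_1$. The ideals $I_j=\sum_{l\leq j}\Phi_l(\K(H_l))$ have dense union in $B$. They satisfy $I_j/I_{j-1}\cong\K(H_j)$ and $B/I_j\cong B_{j+1}$, and the latter quotient is split by $\Phi_{j+1}$. The ideal $I_j$ is generated by $\Phi_j(\K(H_j))$, because $\phi_l(\K(H_{l+1}))$ acts nontrivially on every fibre of $H_l$ for each $l$.

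This composition series shows that $B$ is of type I and has no nonzero finite-dimensional representation. For an algebra of type I, bounded 2-quasitraces are traces, and a nonzero bounded trace or unital quotient yields such a representation. So $B$ has property (S).

In $H_1$ the module $L_w$ has multiplicity $|w|!\leq(|w|+1)!$. Every finite subsum of $H_1$ therefore has nonzero Euler class. It follows that no $\xi\in H_1$ satisfies $\langle\xi,\xi\rangle=1$, since a finite truncation of $\xi$ would vanish nowhere. If $\K(H_1)$ were stable, then $H_1$ would contain a copy of $L_\emptyset\oplus L_\emptyset$. This module is pulled back from a bundle of rank two over $\mathbb{CP}^1$, so it does contain such a $\xi$. Thus the ideal $\K(H_1)$ is not stable, and neither is $B$.

By \cite[Sections 2 and 5]{OPR}, a separable C$^*$-algebra has the Corona Factorization Property if $mx=\infty$ implies $x=\infty$ in its Cuntz semigroup, for all $m\in\N$. So let $b\in(B\otimes\K)_+$ satisfy $m\cl b=\infty$. Fix $j\geq m$ and $R\in\N$. Suppressing $\mathrm{id}_\K$ from the notation, write $b=b_0+\Phi_{j+1}(b')$ with $b_0\in I_j\otimes\K$ and $b'\in(B_{j+1}\otimes\K)_+$. Then $m\cl{b'}=\infty$. Hence there are $v_1,\dots,v_m\in\K(H_{j+1})\otimes\K$ such that $\sum_lv_l^*b'v_l$ is a projection corresponding to the trivial bundle of rank $R$.

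Let $z_i\in\K(H_j)\otimes\K$ act on the $i$th summand $(\pi_i^*H_{j+1})^{\oplus j}$ by the matrix with first column $(\pi_i^*v_1,\dots,\pi_i^*v_m,0,\dots,0)$ and all other columns zero, and let it vanish on the other summands. Then $q_i=z_i^*\phi_j(b')z_i$ is again a trivial projection of rank $R$. The $z_i$ are bounded and tend to $0$ strictly, so $b_0\Phi_j(z_i)\to0$. Consequently
\[
\|\Phi_j(z_i)^*\,b\,\Phi_j(z_i)-\Phi_j(q_i)\|\to0,
\]
and $\Phi_j(q_i)\precsim b$ for large $i$. Since $R$ is arbitrary, $\cl b$ dominates every multiple of a class which is full in $I_j$, and hence all of $Cu(I_j)$. Letting $j\to\infty$ gives $\cl b=\infty$.
\end{proof}

\subsection{$W(A)$ is always hereditary}

\begin{thms}\label{hereditary}
Let $A$ be any C$^*$-algebra, and let $a,b\in(A\otimes\K)_+$ satisfy $b\precsim a$. Then $b$ is Murray--von Neumann equivalent to an element of $\M_2(\her(a))$. In particular, if $a\in\M_n(A)$ then $b$ is equivalent to an element of $\M_{2n}(A)$, and $W(A)$ is hereditary in $Cu(A)$.
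\end{thms}

In stable rank one, embeddings of successive cut-downs of $b$ can be matched up by unitaries, as in \cite{CEI}. We follow the same scheme, but obtain the unitaries from Halmos' dilation of a contraction, which needs only a second copy of $a$.

\begin{proof}
Write $D=A\otimes\K$ and $H=\her(a)$. Choose continuous functions $g_k\colon[0,\infty)\to[0,1]$ which vanish near $0$, equal $1$ on $[1/k,\infty)$, and satisfy $g_{k+1}g_k=g_k$. Put $e_k=g_k(b)$. For each $k$ there is $x_k\in\overline{aD}$ with $x_k^*x_k=e_{k+1}^2$. To see this, take $\epsilon>0$ such that $g_{k+1}$ vanishes on $[0,2\epsilon]$, write $(b-\epsilon)_+=r^*ar$, and let $x_k=a^{1/2}r\psi(b)$, where $\psi(s)=g_{k+1}(s)(s-\epsilon)^{-1/2}$ for $s>\epsilon$ and $\psi(s)=0$ otherwise.

The contraction $T_k=x_kx_{k+1}^*\in H$ satisfies
\[
T_kx_{k+1}e_k=x_ke_k,\qquad T_k^*x_ke_k=x_{k+1}e_k.
\]
In particular $(1-T_k^*T_k)x_{k+1}e_k=0$. So the unitary
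\[
w_k=\begin{pmatrix}T_k&(1-T_kT_k^*)^{1/2}\\-(1-T_k^*T_k)^{1/2}&T_k^*\end{pmatrix}\in\M_2(H+\mathbb C1)
\]
maps the column $(x_{k+1}e_k,0)$ to the column $(x_ke_k,0)$. Define
\[
y_k=w_1\cdots w_{k-1}\begin{pmatrix}x_k\\0\end{pmatrix}.
\]
These columns are contractions with entries in $\overline{aD}$. They satisfy $y_k^*y_k=e_{k+1}^2$ and $y_{k+1}e_k=y_ke_k$. It follows that $y_le_k=y_ke_k$ for all $l\geq k$, and hence that
\[
\|(y_l-y_k)b^{1/2}\|\leq2\|(1-e_k)b^{1/2}\|\leq2k^{-1/2}.
\]
The limit $z=\lim_ky_kb^{1/2}$ satisfies $z^*z=b$ and $zz^*\in\M_2(H)$.
\end{proof}

\begin{rems}{\rm
The quantitative part of \cite[Theorem 4.4.1]{BRTTW} also holds without its finiteness assumption. Suppose that $a\in A$ is strictly positive, that $r_{A,a}<k\in\N$, and that $\lambda(\cl b)\leq n\lambda(\cl a)$ for all functionals $\lambda$. Then $\cl b\leq(n+k)\cl a$ by the definition of $r_{A,a}$, and so $b$ is equivalent to an element of $\M_{2(n+k)}(A)$.}
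\end{rems}

The factor $2$ is optimal, even if one asks only for a representative of the Cuntz class. The example is built on the classical phantom bundles over a mapping telescope.

\begin{props}\label{sharp}
For every $n\geq1$ there are a separable unital C$^*$-algebra $A$ and $b\in(A\otimes\K)_+$ such that $b\precsim1_n$, but $b$ is not Cuntz equivalent to any element of $\M_{2n-1}(A)_+$. For $n\geq2$ one can take $A$ commutative.
\end{props}

\begin{proof}
If $A$ works for $n=2$, then $\M_2(A)$ works for $n=1$. So let $n\geq2$. By Bott periodicity there is a complex vector bundle of rank $n$ over $S^{2n}$ with Euler number $m\neq0$. Fix an integer $p>|m|+1$. Let $T$ be the mapping telescope of a sequence $S_1\to S_2\to\cdots$ of maps of degree $p$ between $(2n-1)$-spheres. Let $T_k\subseteq T$ be the mapping cylinder joining $S_k$ to $S_{k+1}$, and put $\Sigma=\bigsqcup_kS_k$. Then $H^j(T;\Z)=0$ for $0<j<2n-1$. With suitable orientations of the cylinders, the coboundary map $H^{2n-1}(\Sigma;\Z)\to H^{2n}(T,\Sigma;\Z)$ is
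\begin{equation}\label{coboundary}
\prod_k\Z\to\prod_k\Z,\qquad(d_k)_k\mapsto(d_k-pd_{k+1})_k.
\end{equation}

Choose a closed $2n$-disc in each $T_k\setminus\Sigma$. Map $T$ to $S^{2n}$ with degree one on each disc, sending everything outside the interiors of the discs to the base point. Pulling back our bundle gives a continuous projection-valued map $q\colon T\to\M_N(\mathbb C)$ of rank $n$, with a constant value $q_0$ on $\Sigma$. Let $v$ be a unit vector in the range of $q_0$, and let $q_v$ be the projection onto $\mathbb Cv$. The Euler class of $q$ relative to the section $v$ over $\Sigma$ is $(m,m,\dots)$.

Let $Y=(T\times\{0\})\cup(\Sigma\times[0,1])$, and let $A$ be the unitization of $\mathrm C_0(Y)$. We identify $T$ with $T\times\{0\}$. Take a strictly positive $h\in\mathrm C_0(T)$ and define $b\in\M_N(A)_+$ by
\[
b(x,0)=h(x)q(x)\quad(x\in T),\qquad
b(x,t)=h(x)\bigl(q_v+(1-t)(q_0-q_v)\bigr)\quad(x\in\Sigma).
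\]
The bundle $q$ is trivial over $T_1\cup\dots\cup T_k$, which deformation retracts onto $S_{k+1}$. Hence every cut-down of the function $(x,t)\mapsto h(x)q(x)$ is Cuntz below $1_n$. This function dominates $b$, so $b\precsim1_n$.

Suppose that $c\in\M_{2n-1}(A)_+$ is Cuntz equivalent to $b$. Then $c$ and $b$ have the same rank at every point: $1$ on $\Sigma\times\{1\}$, and $n$ on the rest of $Y$. On the latter set, the range of $c$ is a subbundle $V$ of the trivial bundle of rank $2n-1$. Over $T$, the complement of $V$ has rank $n-1$ and therefore has total Chern class $1$. So the Euler class $c_n(V|_T)$ vanishes.

For each $k$ choose $0<\epsilon_k<\min_{T_k}h$. By {\bf F1} there is a matrix function $z_k$ of the form $c^{1/2}r_k$ with $z_k^*z_k=(b-\epsilon_k)_+$. Over $T_k$ it gives an isomorphism from $q$ onto $V$. Over $(S_k\cup S_{k+1})\times[0,1]$, the vector function $z_kv$ vanishes nowhere and takes values in the range of $c$.

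We claim that $z_kv$ and $z_{k+1}v$ are homotopic as nowhere vanishing sections of $V$ over $S_{k+1}\times\{0\}$. At $t=1$ the range of $c$ is a line, so $z_{k+1}v=\varphi z_kv$ there for some continuous $\varphi\colon S_{k+1}\to\mathbb C\setminus\{0\}$. This map is null-homotopic, as $2n-1\geq3$. For $t_0<1$ close to $1$, the segment from $z_{k+1}v$ to $\varphi z_kv$ avoids zero over $S_{k+1}\times\{t_0\}$. So the two sections are homotopic at level $t_0$. Since $V$ is a vector bundle over $S_{k+1}\times[0,t_0]$ and both sections vanish nowhere on this set, they are homotopic at level $0$ as well.

Let $\sigma$ be the section of $V$ over $\Sigma$ which equals $z_kv$ on $S_k$. By the claim, $z_k$ identifies the pair $(q,v)$ with $(V,\sigma)$ over $(T_k,S_k\cup S_{k+1})$, up to a homotopy of the section. The Euler class of $V|_T$ relative to $\sigma$ is therefore $(m,m,\dots)$. Its image in $H^{2n}(T;\Z)$ is zero, so by \eqref{coboundary} there are integers $d_k$ with $d_k-pd_{k+1}=m$ for all $k$. The integers $u_k=(p-1)d_k+m$ then satisfy $u_k=pu_{k+1}$. This forces $u_1=0$, so $p-1$ divides $m$, contrary to the choice of $p$.
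\end{proof}

We have not been able to decide whether exactness can be dropped from the last assertion of Theorem \ref{main}. It enters only through Lemma \ref{avoid}. A positive answer to the following question would remove it.

\begin{qus}
Does every C$^*$-algebra have the splitting property?
\end{qus}

\end{document}
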